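\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Global attraction to standing waves for large solutions of
2D nonlinear Schr\"odinger equations with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study finite energy solutions of arbitrary size to
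$$iu_t+\Delta u=Vu+|u|^{p-1}u+h(x,|u|)u,\qquad (t,x)\in\R\times\R^2 .$$
For every $p>1$, every smooth potential $V$ with inverse-square decay, and a
Baire-generic decaying perturbation $h$, all solutions converge to the set of
standing waves in $L^q(\R^2)$, $2<q<\infty$. No symmetry, spectral condition
or Fermi golden rule is assumed, and long-range powers are included.
For $1<p<3$ and every $h$, in particular $h=0$, one compact subset of $H^1$
attracts all solutions in $L^q$. The proofs rest on a virial estimate whose
radius depends on time, which replaces the Morawetz estimate in the plane.
\end{abstract}

\section{Introduction}
The subject of this paper is the behavior as $t\to\infty$ of solutions to
\begin{equation}\label{NLS}
\left\{\begin{aligned}
&iu_t+\Delta u=Vu+|u|^{p-1}u+h(x,|u|)u\quad\text{on $\R\times\R^2$},\\
&u(0)=u_0\in H^1(\R^2),
\end{aligned}\right.
\end{equation}
where $p>1$, and $V$ and $h$ are real and decay like $|x|^{-2}$. Write
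$$\Phi(x,s)=s^{p-1}+V(x)+h(x,s),\qquad
\Psi(x,s)=2\int_0^s\Phi(x,\sigma)\sigma\,d\sigma .$$
The mass $\int|u|^2dx$ and the energy $\int(|\nabla u|^2+\Psi(x,|u|))dx$ are
conserved. Solutions are therefore global and bounded in $H^1$, and they are
unique in $L^\infty_tH^1_x$ (see \cite[Chapters 3, 4 and 6]{Caz}). Negative
eigenvalues of $-\Delta+V$ give rise to standing waves $e^{-iEt}Q(x)$. The
soliton resolution conjecture predicts that nothing else survives.

For small solutions with $h=0$, this question has a long history. Soffer and
Weinstein \cite{SW1} treated localized data and one eigenvalue. Several
eigenvalues were handled by Tsai--Yau \cite{TY}, Soffer--Weinstein \cite{SW2}
and Cuccagna--Maeda \cite{CM1}, under the nonlinear Fermi golden rule which
goes back to Sigal \cite{Si}. Gustafson, Nakanishi and Tsai \cite{GNT} reached
the energy class in three dimensions. In the plane, Mizumachi \cite{Mi} proved
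that small $H^1$ solutions split into a standing wave and radiation if
$p\ge3$ and $-\Delta+V$ has one eigenvalue and no resonance at zero. Kirr and
Zarnescu \cite{KZ} allowed $p>5/2$ for small localized data. On the line,
Cuccagna and Maeda \cite{CM2} covered all $p>1$ by the virial method of
Kowalczyk, Martel and Mu\~noz (see \cite{KMM}).

Much less is known for large solutions. Tao \cite{T1,T2} constructed compact
attractors in dimensions $d\ge5$. For radial solutions of the defocusing
equation with potential, with $d\ge11$ and $p>1+4/d$, he showed that the
attractor does not depend on the size of the data. Liu and Soffer \cite{LS}
split radial solutions into a free wave and a weakly localized part; see also
Hassell--Jia--Wu \cite{HJW} for recent work on weak forms of the conjecture.
These results do not identify the part that stays behind. Komech \cite{Ko}
conjectured that for a \emph{generic} $U(1)$-invariant equation every finite
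energy solution is attracted to the set of standing waves. This has been
verified for special couplings, such as nonlinearities concentrated at points
\cite{KK}.

We prove this conjecture for the family \eqref{NLS}, for every $p>1$. We also
obtain an attractor independent of the data, as in \cite{T2}, in two dimensions
without symmetry and for $1<p<3$. This range includes the long-range powers
$p\le2$, for which the radiation is not asymptotically free.

As in Martel--Merle \cite{MM}, we classify the limits $U$ of $u(t_j+\cdot)$.
There are three steps.

First, the Morawetz identity in the plane contains a term
$-\int|u|^2|x|^{-3}dx$ of the wrong sign. We cut it off at a radius $\ell(t)$
which returns to a given value $R$ at each time $t_j$ and grows like
$|t-t_j|^{1/2}$ in between. Averaging over $j$ removes the boundary terms and
gives scale-invariant bounds for $U$. Time-dependent Morawetz weights in the
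plane were introduced by Nakanishi \cite{Na}. The way the nonlinearity absorbs
the bad term is modeled on the elliptic estimate of Keller and Osserman
\cite{Ke,Os}.

Second, the same virial identity shows that the regularity of $U$ far from the
origin is governed by the equation far from the origin. In other words $U$
emits no waves. This is a form of the principle that decay implies smoothness
(compare \cite{CKS}).

Third, we add to the equation a tiny term proportional to $\cos(N|u|)u$ and
supported near a point $x_0$. If $|U(t,x_0)|$ varies in time, this term
oscillates at frequencies of order $N$ in the continuous spectrum and must
radiate, in contradiction with the second step. This plays the role of the
Fermi golden rule. Baire's theorem then shows that generically $|U|$ does not
depend on $t$.

Section~\ref{sec:2} contains the main results and the estimates on which they
depend. The theorems are deduced from these estimates in Section~\ref{sec:3},
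and the estimates are proved in Section~\ref{sec:4}.

We end with some notation. We write $r=|x|$, $\la x\ra=(1+r^2)^{1/2}$,
$J(w)=\Im(\bar w\nabla w)$, $\delta_yw=w(\cdot+y)-w$, and
$$\alpha=p-1,\qquad \gamma=\max\{1,2/\alpha\},\qquad\text{so that }
\gamma\alpha\ge2 .$$
We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and
$\chi=0$ on $[2,\infty)$. Let $A_1=\{r<4\}$ and $A_R=\{R<r<4R\}$ for
$R=2,4,8,\dots$. For $w=w(t,x)$ set
$$\|w\|_{\kappa,R}=\sup_{t_0\in\R}R^{\kappa-2}
\|w\|_{L^2((t_0-R^2,t_0+R^2)\times A_R)},\qquad
\|w\|_\kappa=\sup_R\|w\|_{\kappa,R}.$$
Thus $\|w\|_\kappa\lesssim1$ is an averaged form of
$|w|\lesssim\la x\ra^{-\kappa}$.

\section{The main results and preliminaries}\label{sec:2}
Our only hypothesis on the potential is the following.
\begin{itemize}
\item[(H)] $V\in C^\infty(\R^2;\R)$ and
$|\pd^\beta V(x)|\le C_\beta\la x\ra^{-2-|\beta|}$ for all $\beta$.
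\end{itemize}
For a real function $g\in C^1(\R^2\times(0,\infty))$ let
$$\Gamma_g(x,s)=\la x\ra^2\bigl(|g|+s|\pd_sg|+\la x\ra|\nabla_xg|\bigr),
\qquad [g]=\sup\Gamma_g .$$
Let $X$ be the space of real $h\in C^\infty(\R^2\times(0,\infty))$ such that
$\Gamma_h\to0$ as $|x|+s+1/s\to\infty$. We put $h(x,0)=0$, so that $h$ does not
change the linear part of \eqref{NLS}. With the norm $[\,\cdot\,]$ and the
$C^m$ norms on compact sets, $X$ is a Fr\'echet space. Cutting off in $x$ and
in $\log s$ shows that $C_0^\infty(\R^2\times(0,\infty))$ is dense in $X$.
The set of standing wave profiles is
$$\mathcal S=\{Q\in H^1(\R^2)\mid -\Delta Q+\Phi(x,|Q|)Q=EQ
\text{ for some }E\in\R\}.$$

\begin{theorem}\label{thm1}
Assume (H) and let $p>1$. There is a dense $G_\delta$ subset $X_0$ of $X$ such
that for every $h\in X_0$, every $u_0\in H^1(\R^2)$ and every
$q\in(2,\infty)$,
$$\lim_{t\to\infty}\ \inf_{Q\in\mathcal S}\|u(t)-Q\|_{L^q(\R^2)}=0 .$$
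\end{theorem}

The second theorem needs no genericity and applies to $h=0$.

\begin{theorem}\label{thm2}
Assume (H). Let $1<p<3$ and $h\in X$. There are a constant $C$ and a compact
set $\mathcal A\subset H^1(\R^2)$, invariant under the flow, such that
$$|\psi(x)|\le C\la x\ra^{-2/(p-1)}\quad\text{for all $\psi\in\mathcal A$},$$
and such that for every $u_0\in H^1(\R^2)$ and every $q\in(2,\infty)$,
$$\lim_{t\to\infty}\ \inf_{\psi\in\mathcal A}\|u(t)-\psi\|_{L^q(\R^2)}=0 .$$
\end{theorem}

In particular, the mass that can remain trapped is bounded independently of
the data.

\begin{remark}
Theorem~\ref{thm1} cannot hold for all $h$. The function
$h=-s^\alpha\chi(s\la x\ra^{\gamma+1}/\delta)$ belongs to $X$ and tends to $0$
as $\delta\to0$. If $-\Delta+V$ has two negative eigenvalues, then small
solutions $\sum_{j=1,2}c_je^{-iE_jt}\phi_j$ of the linear equation solve
\eqref{NLS} with this $h$. The decay rate in Theorem~\ref{thm2} is optimal:
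$Q=\la x\ra^{-2/\alpha}$ is a static solution for $h=0$ and
$V=\Delta Q/Q-Q^\alpha$, which satisfies (H).
\end{remark}

\begin{remark}
Theorem~\ref{thm1} gives convergence to the set $\mathcal S$, as in the
results on Komech's conjecture quoted above. We do not prove that the frequency
$E$ converges or that the remainder scatters. We do not decide whether
$0\in X_0$. The defocusing sign is essential to the proof.
\end{remark}

In the lemmas below, $V+h$ may be replaced by any $g$ with $[g]<\infty$. The
equation is then
\begin{equation}\label{Eg}
iu_t+\Delta u=f(x,u),\qquad f(x,z)=\Phi(x,|z|)z,\qquad \Phi=s^\alpha+g(x,s).
\end{equation}
Let $\cK(g,n)$ be the set of solutions $U\in C(\R;H^1)$ of \eqref{Eg} with
$$\sup_t\|U(t)\|_{H^1}\le n,\qquad \|U\|_\gamma+\|\nabla U\|_{\gamma+1}\le n .$$
The first two lemmas concern an arbitrary $H^1$ solution $u$ of \eqref{Eg}.

\begin{lemma}\label{limit}
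Let $t_j\to\infty$. A subsequence of $u(t_j+\cdot)$ converges in
$C(I;L^q_{loc})$, for all compact intervals $I$ and all $q<\infty$, to some
$U\in\bigcup_n\cK(g,n)$. If $p\le3$, then
$\|U\|_\gamma+\|\nabla U\|_{\gamma+1}\le n_*$, where $n_*$ depends only on $p$
and $[g]$.
\end{lemma}

\begin{lemma}\label{escape}
For $2<q<\infty$ we have
$\lim_{R\to\infty}\limsup_{t\to\infty}\|u(t)\|_{L^q(r>R)}=0$.
\end{lemma}

The next two lemmas describe the class $\cK(g,n)$.

\begin{lemma}\label{point}
Let $U\in\cK(g,n)$ and $[g]\le B$. There is $C_1=C_1(p,B,n)$ such that
$$\sup_{t,R}\|R^\gamma U(t,R\,\cdot)\|_{H^{3/2}(R^{-1}A_R)}\le C_1,\qquad
|U(t,x)|\le C_1\la x\ra^{-\gamma},$$
and $U$ is H\"older continuous in $(t,x)$, uniformly in terms of $p,B,n$.
If $p\le3$, the bounds depend on $U$ only through
$\|U\|_\gamma+\|\nabla U\|_{\gamma+1}$.
\end{lemma}

\begin{lemma}\label{higher}
In the setting of Lemma~\ref{point}, let $m\ge2$, and let $\mathcal O$ be
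$\R^2$ or $\{r>R_1\}$. Suppose that for $x\in\mathcal O$,
$|z|\le C_1\la x\ra^{-\gamma}$ and $|\beta|+|\nu|\le m$,
\begin{equation}\label{symbol}
|\pd_x^\beta\pd_z^\nu f(x,z)|\le B'\la x\ra^{-2-|\beta|+\gamma(|\nu|-1)},
\end{equation}
where $\pd_z^\nu$ denotes real derivatives. Then
$\sup_t\|U(t)\|_{H^m(D)}\le C$ for every bounded open set $D$ in $\R^2$,
respectively in $\{r>R_2\}$. Here $R_2\ge R_1$ depends only on $m,R_1$, and $C$
depends only on $p,B,B',n,m,R_1,D$.
\end{lemma}

We also use the following known linear estimates. Call $(q,\tilde q)$
admissible if $q>2$ and $1/q+1/\tilde q=1/2$. Let $F$ be supported in a fixed
bounded subset of $\R\times\R^2$, let $\eta\in C_0^\infty(\R\times\R^2)$, and
put $\mathcal IF=\int_{-\infty}^te^{i(t-s)\Delta}F(s)ds$. Then
\begin{gather}
\|\mathcal IF\|_{L^q_tL^{\tilde q}_x}\lesssim
\min\{\|F\|_{L^{4/3}_{t,x}},\|F\|_{L^2_tH^{-1/2}_x}\},\qquad
\|\mathcal IF\|_{L^\infty_tH^{1/2}_x}\lesssim\|F\|_{L^2_{t,x}},\label{str}\\
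\|\eta\,\mathcal IF\|_{L^2_tH^{j+1}_x}\lesssim\|F\|_{L^2_tH^j_x}
\qquad(j=-1,0,1,\dots).\label{kpv}
\end{gather}
The bounds \eqref{str} combine the Strichartz estimate \cite{Caz}, the dual of
the local smoothing estimate \cite{CS}, and the Christ--Kiselev lemma
\cite{ChK}. For $j=0$, \eqref{kpv} is the inhomogeneous smoothing estimate of
\cite{KPV}. The other cases follow by duality and differentiation.

Lemmas~\ref{limit}--\ref{higher} are proved in Section~\ref{sec:4}.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:3}
Lemmas~\ref{limit} and \ref{escape} have the following consequence.
\begin{equation}\label{conv}
\begin{gathered}
\text{Every sequence $t_j\to\infty$ has a subsequence along which}\\
\text{$u(t_j)\to U(0)$ in $L^q(\R^2)$, with $U$ as in Lemma~\ref{limit}.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\mathcal A$ consist of the values $U(0)$ of all $H^1$ solutions with
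$\|U\|_\gamma+\|\nabla U\|_{\gamma+1}\le n_*$. This set is invariant, and it
attracts every solution by \eqref{conv}. By Lemma~\ref{point}, its elements
obey the pointwise bound, are uniformly bounded in $H^{3/2}_{loc}$, and satisfy
$\|\psi\|_{H^1(A_R)}\lesssim R^{1-\gamma}$. Since $\gamma>1$, the set
$\mathcal A$ is precompact in $H^1$. It is closed because the defining norms
are lower semicontinuous.
\end{proof}

We turn to Theorem~\ref{thm1}. Fix $n\in\mathbb N$ and $x_0\in\R^2$. Say that
$g$ is \emph{$(n,x_0)$-bad} if there are $U\in\cK(g,n)$ and $t_1\in[-n,n]$ with
\begin{equation}\label{bad}
\bigl||U(t_1,x_0)|-|U(0,x_0)|\bigr|\ge1/n .
\end{equation}

\begin{lemma}\label{closed}
Suppose that $[g_j]$ is bounded, $[g]<\infty$, and $g_j\to g$ locally uniformly
on $\R^2\times(0,\infty)$. If every $g_j$ is $(n,x_0)$-bad, then so is $g$.
\end{lemma}
\begin{proof}
The nonlinearities $f_j$ converge locally uniformly on $\R^2\times\mathbb C$.
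By Lemma~\ref{point}, a subsequence of the corresponding solutions converges
locally uniformly. The limit lies in $\cK(g,n)$ and satisfies \eqref{bad}.
\end{proof}

The key point is that badness can be destroyed by a small perturbation.

\begin{proposition}\label{dense}
The set of $h\in X$ such that $V+h$ is not $(n,x_0)$-bad is dense in $X$.
\end{proposition}
\begin{proof}
\emph{Step 1: the perturbation.}
Let $h_0\in C_0^\infty(\R^2\times(0,\infty))$, $\delta>0$, and an integer
$m\ge8$ be given. We first remove the singularity of the power at $u=0$ by
setting
$$h_1=h_0-s^\alpha\chi(s\la x\ra^\gamma/\delta).$$
Then $[h_1-h_0]\lesssim\delta^\alpha$, and $h_1=h_0$ for $s\ge2\delta$. The
nonlinearity $f_1$ associated with $V+h_1$ is smooth and satisfies
\eqref{symbol} on $\R^2$ to every order.

Let $C_1$ be the constant of Lemma~\ref{point} for $B=[V+h_1]+1$. Choose
$\beta\in C_0^\infty(0,\infty)$ with $\beta=1$ on $[1/(4n),C_1]$, and
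$\varphi\in C_0^\infty(\{r<1\})$ with $\varphi\ge0$ and $\int\varphi=1$. For
large $N$ put
$$k_N(x,s)=N^{-2m-1}\varphi(N^2(x-x_0))\,\beta(s)\cos(Ns).$$
The $C^m$ norm of $k_N$ and $[k_N]$ are $O(1/N)$. We claim that
\begin{equation}\label{claim}
V+h_1+k_N\text{ is not $(n,x_0)$-bad if $N$ is large.}
\end{equation}
This implies the proposition. Indeed,
$h=h_0+\chi(r/\rho)(h_1-h_0)+k_N$ belongs to $X$, and by Lemma~\ref{closed}
$V+h$ is not bad if $\rho$ is large. It lies in any prescribed neighborhood of
$h_0$ if $\delta$ is small, $m$ is large, and then $N$ is large.

Suppose that $U\in\cK(V+h_1+k_N,n)$ satisfies \eqref{bad}. All constants below
are independent of $N$ and $U$. Set
$$S=N^{-2m-5},\qquad M=4(2m+5),\qquad\text{so that }S=N^{-M/4}.$$
By Lemma~\ref{higher} with $\mathcal O=\R^2$, $U$ is bounded in
$L^\infty_tH^m_{loc}$. By the equation, $U$, $\nabla U$, $U_t$ and $U_{tt}$ are
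bounded near $x_0$, uniformly in $t$.

Since $k_N=0$ for $r>|x_0|+1$, Lemma~\ref{higher} also shows that $U$ is
bounded in $L^\infty_tH^{M+1}_{loc}(r>R_2)$, for some $R_2\ge|x_0|+1$
independent of $N$. Let $v=\chi(r/(R_2+1))U$. Then
\begin{equation}\label{veq}
iv_t+\Delta v=f_1(x,v)+G+\cR,\qquad \cR=k_N(x,|U|)U .
\end{equation}
Here $G$ is supported where the cutoff is not locally constant, so it is
bounded in $L^\infty_tH^M_x$.

\emph{Step 2: $v$ is smooth up to an error of size about $S$.}
Let $a(\xi)=\min\{\la\xi\ra^M,1/S\}$ and $\|w\|_a=\|a(D)w\|_{L^2}$. If $P$ is a
smooth Fourier cutoff to $|\xi|\lesssim N^{1/4}$, then
\begin{equation}\label{sum}
\begin{split}
\|w\|_a&\simeq\|Pw\|_{H^M}+S^{-1}\|w-Pw\|_{L^2}\\
&\simeq\inf_{w=w_1+w_2}\bigl(\|w_1\|_{H^M}+S^{-1}\|w_2\|_{L^2}\bigr).
\end{split}
\end{equation}
We may cut $f_1$ off outside a neighborhood of the support of $v$. The
functions $v$ and $Pv$ are bounded and $f_1(x,0)=0$. Moser's inequality and
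the Lipschitz property of $f_1$ therefore give
\begin{equation}\label{moser}
\|f_1(x,v)\|_a\lesssim\|f_1(x,Pv)\|_{H^M}+S^{-1}\|v-Pv\|_{L^2}
\lesssim\|v\|_a .
\end{equation}

Let $Y$ be supported in a fixed bounded subset of $\R\times\R^2$ and let
$F=iY_t+\Delta Y$, so that $Y=-i\mathcal IF$. Split $\la D\ra^{-1}F$ as in
\eqref{sum}, multiply both resulting pieces of $F$ by a cutoff, and apply
\eqref{kpv} with $j=M-1$ and $j=-1$. This yields
\begin{equation}\label{gain}
\int\|Y\|_a^2\,dt\lesssim\int\|\la D\ra^{-1}F\|_a^2\,dt .
\end{equation}
For every $\varepsilon>0$ we have
$\|\la D\ra^{-1}w\|_a\le\varepsilon\|w\|_a+\varepsilon^{-M}\|w\|_{L^2}$.
The function $\cR$ is $O(N^{-2m-1})$ and is supported in a disc of radius
$N^{-2}$. As the kernel of $(1-\Delta)^{-1}$ has a logarithmic singularity,
$\|\cR\|_{H^{-1}}\lesssim S\sqrt{\log N}$.

Put $Z^2=\sup_{t_0}\int_{t_0-1}^{t_0+1}\|v\|_a^2dt$, which is finite because
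$a$ is bounded. Apply \eqref{gain} to $Y=\chi(|t-t_0|)v$, and use \eqref{veq}
and \eqref{moser}. We obtain
$Z\lesssim\varepsilon Z+C_\varepsilon+\sqrt{\log N}$, and hence
\begin{equation}\label{Z}
Z\lesssim\sqrt{\log N}.
\end{equation}

\emph{Step 3: $\cR$ cannot radiate.}
Let $s(t)=|U(t,x_0)|$. By \eqref{bad}, there is a time at which $s\ge1/(2n)$
and $|s'|\ge1/(2n^2)$. By the bounds on $U_t$ and $U_{tt}$, this time is the
center of an interval of fixed length on which
$$s\ge1/(4n),\qquad 0<c_1\le|s'|\le c_2,\qquad |s''|\lesssim1 .$$
Let $\theta\ne0$ be a translate of a fixed bump function, supported in this
interval. For $\tau>0$ define
$$TF(\tau)=\iint F(t,x)\,e^{i\tau t}J_0(\sqrt\tau\,|x-x_0|)\,dx\,dt,$$
where $J_0$ is the Bessel function. The function
$e^{-i\tau t}J_0(\sqrt\tau|x-x_0|)$ solves the free equation and $\theta v$
has compact support. Therefore $T((i\pd_t+\Delta)(\theta v))=0$, that is,
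$$T(\theta\cR)=-TF_0,\qquad F_0=\theta f_1(x,v)+\theta G+i\theta'v .$$
By \eqref{sum}, \eqref{moser} and \eqref{Z}, we can write $F_0=F_1+F_2$ with
both terms supported in a fixed disc and
$$\|F_1\|_{L^2_tH^M_x}+S^{-1}\|F_2\|_{L^2_{t,x}}\lesssim\sqrt{\log N}.$$
On that disc the $L^2$ norm of $J_0(\sqrt\tau|x-x_0|)$ is $O(\tau^{-1/4})$.
Moreover $TF_1=\tau^{-M/2}T((-\Delta)^{M/2}F_1)$, and $\tau^{-M/2}\le S$ for
$\tau\ge N^{1/2}$. Plancherel's theorem in $t$ gives
\begin{equation}\label{upper}
\|T(\theta\cR)\|_{L^2(\tau\ge N^{1/2})}\lesssim SN^{-1/8}\sqrt{\log N}.
\end{equation}

\emph{Step 4: $\cR$ radiates.}
Let $\Lambda=[c_1N/2,2c_2N]$. On the support of $\theta\cR$ we have
$$\beta(|U|)\cos(N|U|)U=\cos(Ns(t))U(t,x_0)+O(N^{-1}),$$
and $J_0(\sqrt\tau|x-x_0|)=1+O(N^{-3})$ for $\tau\in\Lambda$. Consequently
$$\|S^{-1}T(\theta\cR)-\hat\sigma_+-\hat\sigma_-\|_{L^2(\Lambda)}
\lesssim N^{-1},$$
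where
$$\hat\sigma_\pm(\tau)=\frac12\int\theta(t)U(t,x_0)e^{i(\tau t\pm Ns(t))}dt .$$
Assume $s'>0$; otherwise exchange the signs. One integration by parts gives
$|\hat\sigma_+|\lesssim1/N$ on $\Lambda$, and
$|\hat\sigma_-|\lesssim1/(N+|\tau|)$ outside $\Lambda$. By Plancherel's
theorem, $\|\hat\sigma_-\|_{L^2(\R)}\gtrsim1$. Thus
$\|T(\theta\cR)\|_{L^2(\Lambda)}\gtrsim S$ for large $N$. This contradicts
\eqref{upper} and proves \eqref{claim}.
\end{proof}

The last ingredient is a bounded spectrum argument in the spirit of \cite{KK}.

\begin{lemma}\label{static}
Let $h\in X$ and $U\in\cK(V+h,n)$. If $|U|$ is independent of $t$, then
$U(0)\in\mathcal S$.
\end{lemma}
\begin{proof}
We have $U(t)=e^{-itH}U(0)$ with $H=-\Delta+\Phi(x,|U(0,x)|)$. By
Lemma~\ref{point} the potential of $H$ is $O(\la x\ra^{-2})$, so $H$ has no
positive eigenvalues by Kato's theorem \cite{Ka}. The orbit of $U$ is bounded
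in $H^1$ and has fixed modulus, hence it is precompact in $L^2$. By the RAGE
theorem \cite{RS}, $U(t)=\sum_Ee^{-iEt}Q_E$ with $HQ_E=EQ_E$, where the
eigenvalues $E$ lie in a bounded interval.

It follows that $U$ extends to an entire $H^2$-valued function of exponential
type. Fix $x$ with $U(0,x)\ne0$. The entire function
$U(t,x)\overline{U(\bar t,x)}$ is a nonzero constant, so $U(\cdot,x)$ has no
zeros. By Hadamard's theorem, $U(t,x)=e^{-iE(x)t}U(0,x)$ with $E(x)$ real.
Since $Q_E(x)$ is the time average of $e^{iEt}U(t,x)$, we get
$Q_EQ_{E'}\equiv0$ for $E\ne E'$. The $Q_E$ are continuous, and by unique
continuation a nonzero one cannot vanish on an open set \cite{RS}. Hence at
most one of them is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $X_0$ be the set of $h\in X$ such that $V+h$ is not $(n,x_0)$-bad for any
$n\in\mathbb N$ and $x_0\in\mathbb Q^2$. By Lemma~\ref{closed},
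Proposition~\ref{dense} and Baire's theorem, $X_0$ is a dense $G_\delta$ set.
Let $h\in X_0$ and $U\in\cK(V+h,n)$. The classes $\cK(V+h,n)$ increase with
$n$, so $|U(t,x_0)|=|U(0,x_0)|$ for all $t$ and all rational $x_0$. By
continuity $|U|$ is independent of $t$, and Lemma~\ref{static} gives
$U(0)\in\mathcal S$. The theorem now follows from \eqref{conv}.
\end{proof}

\section{Virial and smoothing estimates}\label{sec:4}
If $iw_t+\Delta w=F$ and $K(t,x)$ is a real vector field, then
\begin{equation}\label{vir}
\begin{split}
\frac d{dt}\int K\cdot J(w)\,dx=\int\Bigl\{&2\pd_jK_k\Re(\pd_jw\,\pd_k\bar w)
-\tfrac12(\Delta\dv K)|w|^2+K_t\cdot J(w)\\
&+\Re\bigl(F\,(2K\cdot\nabla\bar w+\bar w\dv K)\bigr)\Bigr\}dx .
\end{split}
\end{equation}
We use this when $w,\nabla w,F$ are square integrable on the support of $K$,
locally in time, in which case it is justified by mollification. For $w=u$ and
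$F=f(x,u)$, the last term equals
\begin{equation}\label{press}
\begin{split}
\int\Phi\dv(K|u|^2)\,dx
&=\int\bigl\{(\Phi|u|^2-\Psi)\dv K-K\cdot\nabla_x\Psi\bigr\}dx\\
&=c_p\int|u|^{p+1}\dv K\,dx
+O\Bigl(\int\Bigl(\frac{|\dv K|}{\la x\ra^2}+\frac{|K|}{\la x\ra^3}\Bigr)
|u|^2dx\Bigr),
\end{split}
\end{equation}
where $c_p=(p-1)/(p+1)$.

Let $\mu$ be smooth and nondecreasing on $[0,\infty)$, with $\mu=0$ on
$[0,\frac12]$, $\mu(y)=e^{-1/(y-1/2)}$ for $y$ slightly larger than $\frac12$,
and $\mu'>0$ on $(\frac12,5)$. For $y\ge5$ we require either
$$\text{(i)}\ \ \mu'(y)=0\qquad\text{or}\qquad\text{(ii)}\ \ \mu'(y)=y^{-2}.$$
Let $\ell(t)\ge1$ be such that $\ell^2$ is $1$-Lipschitz, so that
$|\ell'|\le1/(2\ell)$. Put
\begin{equation}\label{K}
K=\mu(r/\ell)\frac xr,\qquad
\cD(w)=\frac{\mu'}{\ell}|\pd_rw|^2+\frac\mu r|\nabla_\perp w|^2 ,
\end{equation}
where $\nabla_\perp$ is the angular part of the gradient, and $\mu$ and its
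derivatives are evaluated at $y=r/\ell$. The first term in \eqref{vir} is
$2\cD(w)$, and
$$|K_t\cdot J(w)|\le\ell^{-2}y\mu'|w||\pd_rw|
\le\cD(w)+\ell^{-3}y^2\mu'|w|^2 .$$
Hence the sum of the first three terms in \eqref{vir} is at least
\begin{equation}\label{three}
\cD(w)-Cr^{-3}\omega|w|^2\ \text{ in case (i)},\qquad
\cD(w)-C\ell^{-3}|w|^2\ \text{ in both cases},
\end{equation}
where $\omega=\mu+\mu'+|\mu''|+|\mu'''|$. The error in \eqref{press} is of the
same form as those in \eqref{three}.

Since $r\dv K=\mu+y\mu'$, our choice of $\mu$ near $\frac12$ ensures that
$\omega\lesssim(r\dv K)^{2/(p+1)}$. By Young's inequality,
$$Cr^{-3}\omega|u|^2\le\tfrac12c_p|u|^{p+1}\dv K
+C'r^{-3-4/\alpha}1_{\{r>\ell/2\}} .$$
We use this in case (i) if $p\le3$, and conservation of mass otherwise. Thus in
case (i),
\begin{equation}\label{mor}
\frac d{dt}\int K\cdot J(u)\,dx\ge
\int\bigl(\cD(u)+\tfrac12c_p|u|^{p+1}\dv K\bigr)dx-C_0\,\ell^{-1-2\gamma},
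\end{equation}
where $C_0$ depends only on $p$ and $[g]$ if $p\le3$, and also on the mass if
$p>3$. In case (ii) the same inequality holds with the last term replaced by
$C\ell^{-3}\|u\|_{L^2}^2$. In both cases $\int K\cdot J(u)dx$ is bounded
uniformly in $t$.

\begin{proof}[Proof of Lemma~\ref{limit}]
The solution $u$ is bounded in $H^1$ and $u_t$ is bounded in $H^{-1}$. So a
subsequence converges as stated, and weakly in $H^1$ at each time. The limit
$U$ is a solution bounded in $H^1$, and it is continuous in $H^1$ by
uniqueness.

Fix $R\ge2$ and $t_0$. Passing to a further subsequence, which does not change
$U$, we may assume $t_{j+1}-t_j\ge2R^2$. Use \eqref{mor} with
$$\ell(t)^2=R^2+\min_j|t-t_j-t_0| .$$
On $I_j=\{|t-t_j-t_0|<R^2\}$ we have $R\le\ell\le\sqrt2R$. Hence
$\cD(u)\gtrsim R^{-1}|\nabla u|^2$ and $\dv K\gtrsim R^{-1}$ on
$I_j\times A_R$. The integral of $\ell^{-1-2\gamma}$ over the convex hull of
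$I_1\cup\dots\cup I_k$ is $O(kR^{1-2\gamma})$. Therefore
$$\frac1k\sum_{j=1}^k\int_{I_j}\int_{A_R}(|\nabla u|^2+|u|^{p+1})\,dx\,dt
\lesssim C_0R^{2-2\gamma}+\frac Rk\sup_t\|u(t)\|_{H^1}^2 .$$
Letting $k\to\infty$ and using weak lower semicontinuity, we find
\begin{equation}\label{KO}
\int_{|t-t_0|<R^2}\int_{A_R}(|\nabla U|^2+|U|^{p+1})\,dx\,dt
\lesssim C_0R^{2-2\gamma}.
\end{equation}
This bounds $\|\nabla U\|_{\gamma+1,R}$. If $p\le3$, then
$2-2\gamma=4-\gamma(p+1)$, and H\"older's inequality bounds $\|U\|_{\gamma,R}$.
If $p>3$, then $\gamma=1$ and $\|U\|_{\gamma,R}$ is bounded by the mass. For
$R=1$ both norms are controlled by the $H^1$ bound.

It remains to make the bound for $R=1$ independent of $u$ when $p\le3$. Apply
\eqref{vir} and \eqref{press} to $U$ with $K=\theta^b\chi(r/4)x$, where
$\theta=\chi(|t-t_0|)$ and $b\ge2(p+1)/\alpha$ is an integer. The contribution
of $\{4<r<8\}$ is bounded by \eqref{KO} with $R=2$. Hence
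$$\iint_{A_1}\theta^b(|\nabla U|^2+|U|^{p+1})
\lesssim1+\iint_{A_1}\bigl(\theta^{b-1}|U||\nabla U|+\theta^b|U|^2\bigr),$$
and Young's inequality absorbs the last integral.
\end{proof}

For Lemma~\ref{escape} we use the interaction Morawetz functional of
\cite{CGT,PV}, after collapsing the part of the solution near the origin to a
point mass.

\begin{proof}[Proof of Lemma~\ref{escape}]
Constants in this proof may depend on $u$. Suppose that the lemma fails. By
the Gagliardo--Nirenberg inequality on unit discs, there are $t_j\to\infty$ and
$|x_j|\to\infty$ such that the mass of $u(t_j)$ in the unit disc about $x_j$ is
bounded below. Smoothly localized masses are Lipschitz in $t$. So for some
$c\in(0,1)$,
\begin{equation}\label{bubble}
\int_{|x-x_j|<2}|u(t)|^2dx\ge c\qquad\text{for $|t-t_j|\le c$}.
\end{equation}
We may assume $t_{j+1}\ge t_j+2$ and $|x_j|\ge2^{j+2}$. Let
$\ell(t)^2=\inf_j(|x_j|^2/16+|t-t_j|)$. Then $\ell^{-3}\in L^1(\R)$, and
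\eqref{mor} in case (ii) shows that
$$\cE(t)=\ell^{-3}+\int_{r>\ell}
\Bigl(\frac{\ell}{r^2}|\nabla u|^2+\frac{|u|^{p+1}}r\Bigr)dx$$
is integrable.

Put $\zeta=1-\chi(r/\ell)$ and $w=\zeta u$. Then
$iw_t+\Delta w=\Phi(x,|u|)w+G$, where
$G=2\nabla\zeta\cdot\nabla u+(\Delta\zeta+i\zeta_t)u$ is supported in
$\Sigma=\{\ell\le r\le2\ell\}$. We have
\begin{equation}\label{G}
\|G\|_{L^2}+\|r^{-1}\nabla w\|_{L^2}+\|\nabla(w/r)\|_{L^2}
\lesssim(\cE/\ell)^{1/2}.
\end{equation}
Since $\dv\frac{x-y}{|x-y|}=|x-y|^{-1}$, every $\phi\in H^1$ satisfies
$\int|\phi|^2|x-y|^{-1}dx\le2\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}$. Taking
$\phi=w/r$ gives
\begin{equation}\label{hardy}
\sup_y\int\frac{|w(x)|^2}{|x|^2|x-y|}\,dx\lesssim\ell^{-3/2}\cE^{1/2}\le\cE .
\end{equation}

Let $\nu=|w|^2dx+(\|u\|_{L^2}^2-\|w\|_{L^2}^2)\delta_0$, a positive measure of
constant total mass. Let $b(x)=\la x\ra$ and $K=\nabla b*\nu$. Then $K$ is
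bounded, $0\le\dv K\lesssim|x|^{-1}*\nu$, and
$$K_t=-2D^2b*J(w)+2\int\bigl(\nabla b(x-y)-\nabla b(x)\bigr)
\Im(\bar wG)(y)\,dy .$$
We estimate the terms of \eqref{vir} in four groups.

(a) Take the first two terms with $\nu$ replaced by $|w|^2dx$, together with
the first part of $K_t$. After an integration by parts their sum is
$$\iint\pd_j\pd_kb(x-y)\,\Xi_j\overline{\Xi_k}\,dx\,dy\ge0,\qquad
\Xi=\bar w(y)\nabla w(x)+w(x)\nabla\bar w(y).$$
The point mass contributes at least $-C\ell^{-3}$ to the first two terms,
because $b$ is convex and $|\Delta^2b|\lesssim r^{-3}$.

(b) For $y\in\Sigma$ and $|x|\ge\ell$ we have
$|\nabla b(x-y)-\nabla b(x)|\lesssim\ell/|x|$. So the second part of $K_t$
contributes $O(\ell\|G\|_{L^2}\|r^{-1}\nabla w\|_{L^2})=O(\cE)$.

(c) The term $\Phi w$ contributes $\int\Phi\dv(\zeta^2K|u|^2)dx$. By
\eqref{press} and \eqref{hardy}, this equals
$c_p\int\zeta^2|u|^{p+1}\dv K\,dx+O(\cE)$.

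(d) By the first inequality in \eqref{hardy},
$\sup_y\int_{r<4\ell}|w|^2|x-y|^{-1}dx\lesssim(\ell\cE)^{1/2}$. Also
$\ell^{-1}\le(\ell\cE)^{1/2}$. Hence both $\sup_\Sigma\dv K$ and
$\int_\Sigma|w|^2\dv K\,dx$ are $O((\ell\cE)^{1/2})$, and so
$$\|\nabla w\|_{L^2(\Sigma)}+\|w\dv K\|_{L^2(\Sigma)}\lesssim(\ell\cE)^{1/2}.$$
By \eqref{G}, the contribution of $G$ is $O(\cE)$.

Since $\int K\cdot J(w)dx$ is bounded, we conclude that
$\iint\zeta^2|u|^{p+1}\dv K\,dx\,dt<\infty$. On the other hand, for
$|t-t_j|\le c$ and $|x-x_j|<2$ we have $\zeta=1$, and $\dv K\gtrsim1$ by
\eqref{bubble}. Each $j$ thus contributes a fixed positive amount to the
integral, which is a contradiction.
\end{proof}

Next we show that a solution with scale-invariant decay gains a derivative,
and that the gain at radius $R$ uses no information from $\{r<R/2\}$.

\begin{lemma}\label{smooth}
Let $\kappa\ge2$ and $iw_t+\Delta w=F$. Put
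$$b_\rho=\|\nabla w\|_{\kappa+1,\rho},\qquad
c_\rho=\|w\|_{\kappa,\rho}+\|F\|_{\kappa+2,\rho},$$
where $\rho\ge1$ is dyadic. If $\sup_{\rho\ge R/2}b_\rho/\rho<\infty$, then
$$b_R\le C_\kappa\sup_{\rho\ge R/2}(R/\rho)\,c_\rho .$$
\end{lemma}
\begin{proof}
Denote the last supremum by $c^*_R$. We may assume that it is finite.

Let $R\ge2$. Take $K$ as in \eqref{K}, case (i), with $\ell^2=R^2+|t-t_0|$.
The field $\chi(r/\rho)K$ has compact support in $(t,x)$, so the time integral
of \eqref{vir} for this field vanishes. The terms containing derivatives of
$\chi(r/\rho)$ are $O(\rho^{3-2\kappa})$ and disappear as $\rho\to\infty$. By
\eqref{three},
$$\iint\cD(w)\lesssim\iint_{r>\ell/2}
\bigl(r^{-3}|w|^2+r^{-1}|F||w|+\mu|F||\nabla w|\bigr).$$
For $\ell/2<r<\ell$ we have $\mu^2\lesssim\min\{\mu,\mu'\}$, and hence
$\mu|F||\nabla w|\le\varepsilon\cD(w)+C_\varepsilon r|F|^2$. If $x\in A_\rho$
and $r>\ell/2$, then $|t-t_0|<64\rho^2$. Summing over the annuli and taking the
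supremum over $t_0$, we get
$$b_R^2\lesssim\sum_{\rho\ge R/2}(R/\rho)^{2\kappa-1}c_\rho^2
+\sum_{\rho\ge R}(R/\rho)^{2\kappa-1}c_\rho b_\rho
\lesssim(c_R^*)^2+c_R^*b_R^*,$$
where $b_R^*=\sup_{\rho\ge R}(R/\rho)b_\rho<\infty$. Here we used
$2\kappa-1>2$. The same inequality holds for each $R'\ge R$, and
$(R/R')c^*_{R'}\le c^*_R$, $(R/R')b^*_{R'}\le b^*_R$. It follows that
$(b_R^*)^2\lesssim(c_R^*)^2+c_R^*b_R^*$, and so $b_R\le b_R^*\lesssim c_R^*$.

For $R=1$, use \eqref{vir} with $K=\chi(|t-t_0|)\chi(r/4)x$. It gives
$b_1^2\lesssim b_2^2+(c_1+c_2)(b_1+c_1+c_2)$, that is,
$b_1\lesssim b_2+c_1+c_2$.
\end{proof}

We also need a local form of \eqref{str}. By a cylinder we mean the product of
a bounded time interval with a disc or an annulus.

\begin{lemma}\label{local}
Let $\mathcal C\Subset\mathcal C'$ be cylinders, and let $iw_t+\Delta w=F$ on
$\mathcal C'$.
\begin{itemize}
\item[(a)] We have $\|w\|_{L^\infty H^{1/2}(\mathcal C)}\lesssim
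\|w\|_{L^2H^1(\mathcal C')}+\|F\|_{L^2(\mathcal C')}$.
\item[(b)] If $w\in L^4(\mathcal C')$ and $|F|\le W|w|+|F_0|$ with
$\|W\|_{L^2(\mathcal C')}\le B$, then for every admissible pair,
$$\|w\|_{L^qL^{\tilde q}(\mathcal C)}\le C_B\bigl(
\|w\|_{L^2H^{1/2}(\mathcal C')}+\|F_0\|_{L^2(\mathcal C')}\bigr).$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eta\in C_0^\infty(\mathcal C')$ equal $1$ on $\mathcal C$. Then
$\eta w=-i\mathcal I(\eta F+G)$ with $G=[i\pd_t+\Delta,\eta]w$, and
$\|G\|_{L^2H^{s-1}}\lesssim\|w\|_{L^2H^s(\mathcal C')}$ for $s=1$ and
$s=\frac12$. Part (a) follows from \eqref{str}. For (b), use in addition
$\|W\eta w\|_{L^{4/3}}\le\|W\|_{L^2}\|\eta w\|_{L^4}$, successively on a
bounded number of time intervals on which $\|W\|_{L^2}$ is small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{point}]
Put $U_R(t,x)=R^\gamma U(t_0+R^2t,Rx)$ and
$\mathcal C=(-1,1)\times R^{-1}A_R$. All norms of $U_R$ below are taken over
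$\mathcal C$. An estimate that holds for all $R$ and $t_0$ also holds on a
slightly larger cylinder, so Lemma~\ref{local} can be applied repeatedly.

By assumption $U_R$ is bounded in $L^2H^1$. It solves
$i\pd_tU_R+\Delta U_R=f_R(x,U_R)$, where
$f_R(x,z)=R^{2+\gamma}f(Rx,R^{-\gamma}z)$. Set
$W=1+R^{2-\gamma\alpha}|U_R|^\alpha$. Then $|f_R(x,U_R)|\lesssim W|U_R|$, and
for small $y$,
\begin{equation}\label{diff}
|\delta_y[f_R(x,U_R)]|\lesssim\bigl(W+W(\cdot+y)\bigr)|\delta_yU_R|
+|y||U_R(\cdot+y)| .
\end{equation}
For $q=2$ and $q=4$ we have
\begin{equation}\label{W}
\|W\|_{L^q}^q\lesssim1+\|U_R\|_{L^{2q}}^{2q}.
\end{equation}
If $\alpha\le2$, this is clear from $W\lesssim1+|U_R|^2$. If $\alpha>2$, then
$W=1+R^2|U|^\alpha$ and $|U_R|=R|U|$, and \eqref{W} follows from the
Gagliardo--Nirenberg inequality
$$\int_{A_R}|U|^{\alpha q}dx\lesssim\|U\|_{H^1}^{(\alpha-2)q}
\int_{A_R}|U|^{2q}dx .$$
This is the only place where the size of $\|U\|_{H^1}$ enters.

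The identity $\pd_t|U_R|^2=-2\dv J(U_R)$ and the $L^2H^1$ bound show that $U_R$
is bounded in $L^\infty L^2$. By interpolation it is bounded in $L^4$ and in
$L^8L^{8/3}$. Hence $\|W\|_{L^2}\lesssim1$. Now Lemma~\ref{local}(b) and
\eqref{diff} give
$$\|\delta_yU_R\|_{L^8L^{8/3}(\mathcal C)}\lesssim
\|\delta_yU_R\|_{L^2H^{1/2}(\mathcal C')}+|y| .$$
Square this and integrate against $|y|^{-3}dy$ over small $y$. The right-hand
side is controlled by the $L^2H^1$ norm of $U_R$. By Minkowski's inequality,
$U_R$ is bounded in $L^8_tB^{1/2}_{8/3,2}$, which embeds in $L^8_{t,x}$. Thus
$\|W\|_{L^4}\lesssim1$.

Next let $0<|y|\le1/10$, $w=\delta_yU/|y|$ and $\kappa=\gamma+1$. Define $b_R$
and $c_R$ as in Lemma~\ref{smooth}. Then $b_R\lesssim R/|y|$. The rescaled
function $w_R=\delta_{y/R}U_R/|y/R|$ is bounded in $L^2$. By
Lemma~\ref{local}(b), \eqref{diff} and interpolation,
$$\|w_R\|_{L^4}\lesssim1+\max_{R/2\le\rho\le2R}b_\rho^{1/2}.$$
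By \eqref{diff} and the bound for $\|W\|_{L^4}$, $c_R$ obeys the same estimate.
For $R_*\ge1$ put $b_*=\sup_R\min\{1,R_*/R\}b_R$, which is finite.
Lemma~\ref{smooth} gives $b_*\lesssim1+b_*^{1/2}$, so $b_*\lesssim1$ uniformly
in $R_*$ and $y$. Letting $R_*\to\infty$ and $y\to0$, we obtain
\begin{equation}\label{H2}
\|\nabla^2U\|_{\gamma+2}+\|\nabla[f(x,U)]\|_{\gamma+3}\lesssim1 .
\end{equation}

Lemma~\ref{local}(a), applied to $U_R$ and $\nabla U_R$, now bounds $U_R$ in
$L^\infty H^{3/2}$, and hence in $L^\infty$. By the equation, $\pd_tU_R$ is
bounded in $L^\infty H^{-1/2}$. So $U_R$ is bounded in $C_t^{1/8}H_x^{5/4}$,
which gives the H\"older continuity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{higher}]
We prove by induction on $j=2,\dots,m+1$ that
\begin{equation}\label{ind}
\|\nabla^iU\|_{\gamma+i,R}\lesssim1\qquad\text{for $0\le i\le j$}.
\end{equation}
If $\mathcal O=\R^2$, this is asserted for all $R$. Otherwise it is asserted
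for $R\ge8^j\max\{1,R_1\}$. The case $j=2$ is \eqref{H2}.

Assume \eqref{ind} for some $j\le m$. By \eqref{symbol}, the derivatives of
$f_R$ of order at most $m$ are bounded along $U_R$. Since $U_R$ is bounded,
Moser's inequality gives $\|f_R(x,U_R)\|_{H^j}\lesssim1+\|U_R\|_{H^j}$ at each
time. Hence $\|\nabla^j[f(x,U)]\|_{\gamma+j+2,R}\lesssim1$. Apply
Lemma~\ref{smooth} to $w=\delta_y\pd^\beta U/|y|$, with $|\beta|=j-1$ and
$\kappa=\gamma+j$. By \eqref{ind}, $b_\rho\lesssim\rho/|y|$ and
$c_\rho\lesssim1$. Letting $y\to0$ yields \eqref{ind} for $j+1$.

Finally, apply Lemma~\ref{local}(a) to $\pd^\beta U$ for $|\beta|\le m$. This
gives the required bound in $L^\infty_tH^m_x$.
\end{proof}

\end{document}
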